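\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{propa*}{Proposition A}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\A{\mathbb A}\def\F{\mathbb F}\def\T{\mathbb T}
\def\OO{\mathcal O}\def\oo{\mathfrak o}
\def\m{\mathfrak m}\def\n{\mathfrak n}\def\fa{\mathfrak a}
\def\SSS{\mathcal S}\def\MM{\mathcal M}\def\CC{\mathcal C}
\def\PP{\mathcal P}\def\KK{\mathcal K}\def\cA{\mathcal A}\def\cZ{\mathcal Z}
\def\GL{{\rm GL}}\def\PGL{{\rm PGL}}\def\GSp{{\rm GSp}}\def\Sp{{\rm Sp}}\def\SO{{\rm SO}}
\def\rb{\bar\rho}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
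\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\diag}{diag}

\title[Linear periods of torsion classes]{A symplecticity result for\\ the linear periods of torsion classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a totally real or CM field, $n\geq 2$ and $p$ an odd prime. If a cusp form on $\GL_{2n}/F$ has a non-zero period over $\GL_n\times\GL_n$, then its exterior square $L$-function has a pole, by a theorem of Bump--Friedberg. In this paper, we prove the counterpart for torsion classes: If the cycle of $\GL_n\times\GL_n$ is non-zero in cohomology modulo $p^r$ at a non-Eisenstein maximal ideal, then the attached Galois representation is symplectic. Level and weight are arbitrary and no lift to characteristic zero is required. We assume that the Galois image contains two elements of a prescribed shape. Over totally real fields, we also obtain a converse after a finite extension of $F$.
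\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{General background}
Let $F$ be a number field, $G=\GL_{2n}/F$ and $H=\GL_n\times\GL_n$. Let $\Pi$ be a cuspidal automorphic representation of $G(\A)$ with trivial central character. By the work of Jacquet--Shalika \cite{JS}, Bump--Friedberg \cite{BF} and Friedberg--Jacquet \cite{FJ}, $\Pi$ has a non-zero period over $H$ if and only if $L(s,\Pi,\Lambda^2)$ has a pole at $s=1$ and $L(\tfrac12,\Pi)\neq 0$. The pole says that the parameter of $\Pi$ is symplectic. This is a model case of the conjectures of Sakellaridis--Venkatesh \cite{SV}. For its geometric side, see \cite{CDMN}.

For cohomological $\Pi$, the period is integration over a cycle in the locally symmetric space of $G$. Ash--Ginzburg \cite{AG} and Grobner--Raghuram \cite{GR} used this cycle to study the critical values of $L(s,\Pi)$. Grobner \cite{Gro} used it to show that $L(\tfrac12,\Pi)\cdot{\rm Res}_{s=1}L(s,\Pi,\Lambda^2)$ is an algebraic multiple of a top-degree Whittaker period, up to an archimedean constant.

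The cycle, however, is an integral class, and integral cohomology is expected to contain many systems of Hecke eigenvalues which belong to no automorphic form, cf.\ \cite{BV}. Over totally real and CM fields, Scholze \cite{Sch} attached Galois representations to all of them. A torsion class has no exterior square $L$-function, but one may ask whether the exterior square of its Galois representation has the invariant line predicted by a pole. So: {\it Does the cycle see only symplectic Galois representations?}

It is easy to show that it sees only self-dual ones. The difficulty is the sign, because $\SO_{2n}$ and $\Sp_{2n}$ have the same characteristic polynomials. The proof in \cite{BF} obtains the sign from the pole of an Euler product, which has no meaning modulo $p$. The vanishing theorems of Ash--Ginzburg--Rallis \cite{AGR}, the sign theorem of Bella\"iche--Chenevier \cite{BC} and the integral period relations of Tilouine--Urban \cite{TU} and Ricoul \cite{Ric} all start from automorphic forms. Treumann--Venkatesh \cite{TV} prove functoriality for torsion classes, but along automorphisms of order $p$. To our knowledge, the question above has not been answered for torsion classes in any rank $n\geq2$.

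\subsection{The main results of this paper}
Let $F$ be totally real or CM, $N=2n\geq 4$, and let $p$ be odd. Let $\varepsilon$ be the $p$-adic cyclotomic character of $G_F$ and $\nu:=\varepsilon^{1-N}$. We consider two conditions on a representation $\rb:G_F\to\GL_N(\overline\F_p)$.
\begin{itemize}
\item[(A)] There is $\sigma\in G_F$ with $\bar\varepsilon(\sigma)=-1$, such that $1$ and $-1$ are simple eigenvalues of $\rb(\sigma)$ and no other two eigenvalues have sum zero.
\item[(B)] There is $\tau\in[G_F,G_F]$, such that $1$ is not an eigenvalue of $\rb(\tau)$.
\end{itemize}
They resemble the usual hypotheses in the theory of Euler systems. For $p\geq 5$ both hold as soon as the image of $\rb\times\bar\varepsilon$ contains the pairs $(\diag(g,\pm{}^tg^{-1}),\pm1)$, $g\in\GL_n(\F_p)$: For (A) take $g=\diag(1,2,\dots,2)$, and for (B) take $g\in{\rm SL}_n(\F_p)$ without fixed vectors. These matrices are both symplectic and orthogonal similitudes, so the conditions do not prejudge the sign.

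Let $\SSS_K$ be the locally symmetric space of $G$ of a neat level $K$, and let $V$ be a coefficient system modulo $p^r$. The translates of the cycle of $H$, twisted by characters of $\det h_1/\det h_2$, generate a Hecke submodule
$$Z(K,V)\subseteq H^b(\SSS_K,V),\qquad b:=n^2[F:\Q].$$
See \S\ref{sect:zeta} for the precise definition. Our main result is the following.

\begin{thm}\label{thm:intro1}
Let $\m$ be a maximal ideal of the Hecke algebra, whose Galois representation $\rb_\m$ is irreducible and satisfies {\rm (A)} and {\rm (B)}. If $Z(K,V)_\m\neq0$, then $\rb_\m$ is symplectic with multiplier $\bar\nu$. Moreover, the Hecke algebra of $Z(K,V)_\m$, modulo a nilpotent ideal of exponent bounded in terms of $n$ and $[F:\Q]$, carries a Galois representation with values in $\GSp_{2n}$.
\end{thm}

This is proved in \S\ref{sect:main}, see Thm.\ \ref{thm:main}. By Poincar\'e duality it takes the form of the classical statement, cf.\ Cor.\ \ref{cor:eigen}:

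\begin{cor}
A compactly supported Hecke eigenclass modulo $p$ with a non-zero period over $\GL_n\times\GL_n$ has a symplectic Galois representation, provided that this representation is irreducible and satisfies {\rm (A)} and {\rm (B)}.
\end{cor}

Combined with potential automorphy, this characterizes the symplectic representations of a totally real field by their periods. See Thm.\ \ref{thm:converse}.

\begin{thm}\label{thm:intro2}
Let $F$ be totally real and let $\rb:G_F\to\GL_{2n}(\overline\F_p)$ be irreducible and satisfy {\rm (A)} and {\rm (B)}. Then $\rb$ is symplectic with multiplier $\bar\nu$, if and only if it occurs in some $Z(K,V)$ over a finite totally real extension of $F$, linearly disjoint from the field cut out by $\rb\times\bar\varepsilon$.
\end{thm}

Let us describe the proof of Thm.\ \ref{thm:intro1}. Suppose that $\rb_\m$ is orthogonal, and let $v$ be a prime with Frobenius $\sigma$, so $q_v\equiv-1$ mod $p$. At such a prime the Steinberg representation of $\GL_2$ is congruent to supercuspidal ones, cf.\ Vign\'eras \cite{Vig}. The parameters of the latter are symplectic, whereas every orthogonal deformation of $\rb_\m$ is unramified at $v$. This is how the sign becomes visible. We lift the cycle to a level which sees these supercuspidal representations (\S\ref{sect:local}). There it is killed by a bounded power of an operator $Y_v$, which measures ramification. Since the self-duality relations kill the cycle as a {\it cocycle}, it even lifts to the Koszul complex of these powers, for any number of primes $v$ at once. With enough primes, the map from this Koszul complex back to the original level is zero in degree $b$ (\S\ref{sect:vanishing}). One factor per prime is lost on the way. We remove these factors by twisting, using (B) and a norm relation in the manner of Mazur--Tate \cite{MT}. Playing off many auxiliary primes against a bounded cohomological degree was suggested by the method of Calegari--Geraghty \cite{CG}.

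We do not use the conjecture of \cite{CG} that cohomology vanishes outside the cuspidal range. For totally real $F$, where $b$ is the bottom degree, that conjecture would reduce the case of algebraic weights to characteristic zero. For CM fields, $b$ lies in the interior of the range and there is no such reduction. We do not know whether (A) and (B) can be removed. Like \cite{Sch}, our results are unconditional if $F$ contains an imaginary quadratic field. For the other fields they rest on the endoscopic classification \cite{Art,Mok}.

\section{Notation and conventions}

\subsection{Number fields and coefficients}
We keep $F$, $p$, $N=2n$ and $\nu$ as above. For a finite place $v$ we write $\oo_v$, $\varpi_v$, $q_v$ and $\Frob_v$ for the ring of integers, a uniformizer, the order of the residue field and a geometric Frobenius. Let $F^\times_+$ be the group of totally positive elements. A finite set $S$ of finite places is called {\it full}, if it consists of all places above certain rational primes, including $2$, $p$ and the ramified ones, and if there are quadratic Hecke characters of every signature, unramified outside $S$.

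Let $\OO$ be the ring of integers of a finite extension of $W(\overline\F_p)[1/p]$, $k=\overline\F_p$ its residue field, and $R:=\OO/p^r$. The functor $M^\vee:=\Hom_R(M,R)$ is exact.

\subsection{Algebraic groups and real Lie groups}
We embed $H$ block-diagonally into $G$ and identify $G/H$ with the variety of involutions whose two eigenspaces have dimension $n$. Put $G(F)^+:=G(F)\cap G_\infty^\circ$ and $H(F)^+:=H(F)\cap H_\infty^\circ$. Let $K_\infty^\circ$ be the standard maximal compact subgroup of $G^\circ_\infty$, let $D:=G_\infty^\circ/\R_{>0}K_\infty^\circ$, and let $D_H$ be the $H^\circ_\infty$-orbit of the base point. It has codimension $b$. We fix a co-orientation of $D_H$.

\subsection{Levels and Hecke algebras}
Let $S$ be full and let $K=K_S\prod_{v\notin S}K_v$, $K_v=G(\oo_v)$, be a neat compact open subgroup of $G(\A_f)$. Let $V$ be an $R$-module of finite length with a smooth action of $K_S$. This includes the reductions of lattices in all algebraic representations. We put
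$$\SSS_K:=G(F)^+\backslash (D\times G(\A_f)/K).$$
Let $T_{v,i}$, $0\leq i\leq N$, be the Hecke operator of $\diag(\varpi_v1_i,1_{N-i})$, and let $\T^S$ be the spherical Hecke algebra over $\OO$ outside $S$. We write
$$P_v(u):=\sum_{i=0}^N(-1)^iq_v^{i(i-1)/2}T_{v,i}\,u^{N-i}.$$
The {\it self-duality ideal} $\fa^S\subset\T^S$ is generated by all $T_{v,i}-T_{v,N-i}$.

\subsection{Cohomology of locally symmetric spaces}\label{sect:cochains}
Consider the smooth singular simplices $\mathbf s$ of $D$ which, together with all their faces, are transverse to $\gamma D_H$ for every $\gamma\in G(F)^+$. By Sard's theorem they compute the homology of $D$. Let $\CC^i$ be the module of $R$-valued functions of pairs $(\mathbf s,g)$, $\dim\mathbf s=i$, $g\in G(\A_f)$, which are invariant under $G(F)^+$ and right-invariant under some open subgroup. Then $\CC^\bullet$ is a complex of smooth $G(\A_f)$-modules.

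For a bounded complex $\PP$ of smooth $R[G(\A_f)]$-modules, we let $H^i(\PP)$ be the cohomology of the total complex $\Hom_{G(\A_f)}(\PP,\CC^\bullet)$. Write $\ind$ for compact induction. If $K'\subseteq K$ is open and $M$ is a smooth $R[K']$-module of finite length, then
$$H^i(\ind_{K'}M)=H^i(\SSS_{K'},M^\vee),$$
which has finite length. By neatness, $G(F)^+\times K'$ acts freely on the pairs $(\mathbf s,g)$, so $M\mapsto\Hom_{K'}(M,\CC^i)$ is exact. Hence, if $\PP$ is induced from a complex of such modules in homological degrees $\geq0$, there is a first-quadrant spectral sequence
\begin{equation}\label{eq:ss}
E_2^{i,j}=H^i(H_j(\PP))\ \Longrightarrow\ H^{i+j}(\PP).
\end{equation}
It is functorial for all $G(\A_f)$-equivariant chain maps.

\section{Linear cycles}

\subsection{The map $\zeta$}\label{sect:zeta}
Let $\Lambda$ be a commutative $R$-algebra, free of finite rank, and $\chi:\A_f^\times/F_+^\times\to\Lambda^\times$ a smooth character. For $h=(h_1,h_2)\in H(\A_f)$ put $\chi(h):=\chi(\det h_1/\det h_2)$. Let $\MM_\chi$ be the module of smooth functions $\varphi:G(\A_f)\to\Lambda$ with $\varphi(gh)=\chi(h)\varphi(g)$, compactly supported modulo $H(\A_f)$. The group $G(\A_f)$ acts by left translation. Using intersection numbers, we set
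\begin{equation}\label{eq:zeta}
\zeta(\varphi)(\mathbf s,g):=\sum_{\gamma\in G(F)^+/H(F)^+}(\mathbf s\cdot\gamma D_H)\ \varphi(g^{-1}\gamma).
\end{equation}
The involutions attached to the $\gamma$ which contribute lie in a compact subset of $M_N(\A)$, so the sum is finite. A boundary has intersection number zero with $\gamma D_H$. Therefore $\zeta$ is a $G(\A_f)$-equivariant map from $\MM_\chi$ to the cocycles in $\CC^b\otimes_R\Lambda$.

If $\chi$ is unramified at $v$, the {\it basic function} $\varphi_{0,v}$ is the $K_v$-invariant function with support $K_vH(F_v)$ and value $1$ at the identity. Now let $\Lambda=R$, let $\chi$ be unramified outside $S$, and let $\varphi_S$ be a $K_S$-equivariant map from $V^\vee$ to the $S$-component of $\MM_\chi$. We call
$$z(\chi,\varphi_S):=\Big[\zeta\circ\big(\varphi_S\otimes\textstyle\bigotimes_{v\notin S}\varphi_{0,v}\big)\Big]\in H^b(\SSS_K,V)$$
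a {\it linear cycle}. Its cup product with a compactly supported class of complementary degree is the $\chi$-twisted period of that class over $H$, as in \cite{AG,GR,Gro}. We let $Z(K,V)$ be the $\T^S$-module generated by all linear cycles.

\subsection{Two identities for the basic function}\label{sect:basic}
We fix $v\notin S$ and drop it from the notation. Let $t$ be an indeterminate. Let $\MM$ be the local analogue of $\MM_\chi$ with values in $\OO[t^{\pm1}]$, for the unramified character with $\chi(\varpi)=t^{-1}$.

Write $F_v^N=E^+\oplus E^-$ for the decomposition defining $H$. A lattice $L$ is {\it split} if $L=L^+\oplus L^-$, where $L^\pm:=L\cap E^\pm$. A $K_v$-invariant element of $\MM$ is a function of the lattice $L=g^{-1}\oo^N$. The function $\varphi_0$ is supported on the split lattices. It is multiplied by $t^{\pm1}$ when $L^\pm$ is replaced by a sublattice of index $q$. The operator $T_i$ sums over the $L'$ of index $q^i$ with $\varpi L\subseteq L'\subseteq L$.

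\begin{lem}\label{lem:basic}
\begin{enumerate}
\item We have $T_i\varphi_0=T_{N-i}\varphi_0$ for $0\leq i\leq N$.
\item Let $\Omega$ be the set of lattices with $L/(L^+\oplus L^-)\cong\F_q^n$. It is one $H(F_v)$-orbit, and $\det h_1/\det h_2\equiv1$ mod $\varpi$ on its stabilizers. Modulo $q-1$ and $t-1$, the function $\sum_i(-1)^{n+i}T_i\varphi_0$ is the characteristic function of $\Omega$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $L^\flat:=L^+\oplus L^-$ and let $L^\sharp$ be the sum of the projections of $L$ to $E^+$ and $E^-$. Then $L/L^\flat$ is the graph of an isomorphism $L^{\sharp,+}/L^+\cong L^{\sharp,-}/L^-$. This gives the assertions about $\Omega$.

A split $L'$ lies between $\varpi L$ and $L$ if and only if it lies between $\varpi L^\sharp$ and $L^\flat$. There is no such $L'$ unless $L/L^\flat\cong\F_q^{n-a}$ for some $a$. In that case $L^\flat/\varpi L^\sharp\cong\F_q^a\oplus\F_q^a$, and
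$$(T_i\varphi_0)(L)=\varphi_0(L^\flat)\sum_{j+j'=i-n+a}\binom aj_{\!q}\binom a{j'}_{\!q}\,t^{j-j'}.$$
The substitution $(j,j')\mapsto(a-j',a-j)$ proves (1). For $q=t=1$, the alternating sum in (2) equals $(-1)^a(1-1)^{2a}$. This is $1$ if $a=0$, and $0$ otherwise.
\end{proof}

In particular, $\fa^S$ kills $Z(K,V)$.

\section{Facts and conventions for Galois representations}

\subsection{The module $W$ and the operator $Y$}\label{sect:W}
Let $q$ be odd and let $p^m$ be the exact power of $p$ dividing $q+1$. Assume $m\geq2$. Put $\Gamma:=\PGL_2(\F_q)$, and let $\gamma_0\in\Gamma$ be the image of a generator of $\F_{q^2}^\times$. The principal $p$-block of $\Gamma$ consists of the trivial representation, the Steinberg representation St, and the cuspidal representations $\pi_\vartheta=\pi_{\vartheta^{-1}}$, where $\vartheta\neq1$ is a character of $\langle\gamma_0\rangle$ of $p$-power order. Let $e\in\Z_p[\Gamma]$ be its idempotent. We define the central element
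$$Y:=-2-q^{-1}\cdot(\text{sum of the conjugates of }\gamma_0)\in\Z_p[\Gamma].$$
There are $q(q-1)$ conjugates. By the character table, $Y$ acts on $\mathbf 1$, St and $\pi_\vartheta$ by
\begin{equation}\label{eq:Y}
-(q+1),\qquad -(q+1)/q,\qquad y_\vartheta:=\vartheta(\gamma_0)+\vartheta(\gamma_0)^{-1}-2,
\end{equation}
respectively. Let $\psi:\F_q\to\OO^\times$ be a non-trivial character of the upper unipotent subgroup $U$, and put $W:=e\cdot{\rm Ind}_U^\Gamma\psi$. This is a projective $\OO[\Gamma]$-module. In characteristic zero it is the sum of St and the $\pi_\vartheta$.

If $q=q_v$, let $J_v\subset K_v$ be the standard parahoric subgroup of type $(2,N-2)$. It acts on $W_v:=W$ through its quotient $\Gamma$, with kernel $J_v^0$. We let $\iota_v$ be an element of inertia at $v$ which maps to the chosen generator of $\F_{q^2}^\times$.

\subsection{Galois representations}\label{sect:galois}
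By \cite{Sch}, a maximal ideal $\m\subset\T^S$ in the support of $H^*(\SSS_K,V)$ has a semisimple representation $\rb_\m:G_F\to\GL_N(k)$, such that $\Frob_v$ has characteristic polynomial $P_v$ mod $\m$ for all $v\notin S$. By Chebotarev's theorem, localization of cohomology at $\m$ is therefore unaffected by enlarging $S$. From now on, $\rb_\m$ is irreducible.

Let $Q$ be a finite set of primes $v\notin S$ of degree one, with distinct residue characteristics and $q_v\equiv-1$ mod $p^{r+1}$. Let $K_Q$ be obtained from $K$ by replacing $K_v$ by $J_v$ for $v\in Q$, and put
$$\PP_Q:=\ind_{K_Q}\Big(V^\vee\otimes\bigotimes_{v\in Q}W_v\Big).$$
This module has commuting endomorphisms $Y_v$. Let $S'\supseteq S\cup Q$ be full and let $\T$ be the image of $\T^{S'}[Y_v:v\in Q]$ in the endomorphisms of $\bigoplus_{i\leq b}H^i(\PP_Q)_\m$. It is Artinian and local (or zero).

\begin{prop}\label{prop:galois}
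There is an integer $\delta\geq1$, depending only on $n$ and $[F:\Q]$, an ideal $I\subset\T$ with $I^\delta=0$, and a continuous lift $\rho:G_F\to\GL_N(\T/I)$ of $\rb_\m$, unramified outside $S'$, such that $\rho(\Frob_w)$ has characteristic polynomial $P_w$ for $w\notin S'$, and
$$\big(\trace\rho(\iota_v)+\trace\rho(\iota_v^{-1})-2N-2Y_v\big)^\delta=0\qquad\text{for all } v\in Q.$$
\end{prop}

The last assertion is an instance of local-global compatibility away from $p$, for which see \cite[\S3]{ACC} and \cite{Hev}. We include the argument for the one trace that we need. As in \cite{CLH}, it consists in following a trace through Scholze's construction.

\begin{proof}
We call an element or ideal {\it negligible}, if it is nilpotent of exponent bounded in terms of $n$ and $[F:\Q]$. At the cost of a negligible ideal, the Hochschild--Serre spectral sequence reduces us to trivial coefficients at a smaller level. Each eigenspace of $\pi_0(G_\infty)$ in our cohomology is a quadratic twist, unramified outside $S$, of cohomology considered in \cite{Sch}. So $\rho$ exists by \cite[Thm.\ V.4.1]{Sch} and \cite[Thm.\ 2.22]{Che}.

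Fix $v\in Q$. As $W_v$ is a direct summand of $e\OO[\Gamma]$, the same reductions leave us with $eH^i(\SSS_{K'},R)_\m$, where $K'_v=J_v^0$ and $K'$ is maximal at the other places of the same residue characteristic. This module is interior, by \cite[\S4]{NT}.

Let $\tilde G$ be $\Sp_{2N}$ if $F$ is totally real, and $U(N,N)$ if $F$ is CM. Put $\kappa=2$, resp.\ $\kappa=1$. In the second case $v$ is split, so the local group is $\GL_{2N}(F_v)$. In \cite[\S V.2]{Sch}, interior cohomology is realized as a subquotient of the boundary cohomology of $\tilde G$. At $v$, take the standard parahoric subgroup of $\tilde G$ with reductive quotient $\GL_2\times\GL_{N-2}$, resp.\ $\GL_2\times\GL_{N-2}\times\GL_N$. We use the kernel of its map to $\Gamma$ as the level. Then $\Gamma$ acts on all spaces in this construction, commuting with all maps and with the unramified Hecke operators.

Consider first the $e$-part of a space of classical cusp forms on $\tilde G$ of this level. Its Hecke algebra carries a Galois determinant $\tilde\rho$ of dimension $2N+1$, resp.\ $2N$, see \cite[\S V.1]{Sch}. Put
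$$\Delta:=\trace\tilde\rho(\iota_v)-\dim\tilde\rho-\kappa Y.$$
A local component which contains $\mathbf 1$ or St is Iwahori-spherical. A local component which contains $\pi_\vartheta$ has a cuspidal support consisting of unramified characters and a depth-zero supercuspidal representation of $\GL_2$ of type $\pi_\vartheta$. The transfer to the general linear group respects semisimple parameters (see \cite{Moe}, resp.\ \cite{Shin}), and local-global compatibility holds there for (conjugate) self-dual representations. So $\trace\tilde\rho(\iota_v)-\dim\tilde\rho$ equals $0$ in the first case and $\kappa y_\vartheta$ in the second. By \eqref{eq:Y},
$$\Delta\big(\Delta-\kappa(q+1)\big)\big(\Delta-\kappa(q+1)/q\big)=0.$$
Hence $\Delta^3\equiv0$ mod $p^r$. The same holds for $\iota_v^{-1}$.

Now \cite[Thm.\ IV.3.1]{Sch} says that the {\it full} prime-to-$p$ Hecke algebra, which contains $e$ and $Y$, acts on compactly supported completed cohomology modulo $p^r$ continuously for the topology defined by classical cusp forms. So the relation holds there too. The passage to the boundary at finite level in \cite[\S V.2]{Sch} uses the Hochschild--Serre spectral sequence, Poincar\'e duality (for which $e$ and $Y$ are self-adjoint) and a long exact sequence. Each step costs a negligible ideal. Thus $\Delta$ is negligible on our module.

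There, up to twisting the summands by powers of $\varepsilon$, we have $\tilde\rho=\rho\oplus\rho^\vee\oplus\mathbf 1$, resp.\ $\tilde\rho=\rho\oplus\rho^{c,\vee}$. This settles the totally real case. In the CM case, we have shown that
$$\trace\rho(\iota_v)+\trace\rho^{c,\vee}(\iota_v)-(N+Y)-N$$
is negligible. Choose a quadratic Hecke character $\eta$, ramified at $v$ and unramified at $v^c$, so $\eta(\iota_v)=-1$. Twist the cohomology by $\eta\circ\det$ and repeat the argument, with the representations of $\GL_2\times\GL_{N-2}$ twisted accordingly. We find that
$$-\trace\rho(\iota_v)+\trace\rho^{c,\vee}(\iota_v)+(N+Y)-N$$
is negligible. Subtracting, so is $\trace\rho(\iota_v)-N-Y$, and likewise for $\iota_v^{-1}$.
\end{proof}

\subsection{Self-dual deformations}
\begin{lem}\label{lem:sign}
Assume $\fa^S\subseteq\m$. Then $\rb_\m$ is orthogonal or symplectic with multiplier $\bar\nu$, and $\rho$ mod $\fa^{S'}$ is of the same type with multiplier $\nu$.
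\end{lem}
\begin{proof}
Modulo $\fa^{S'}$, the polynomial $P_w$ is invariant under replacing each root $x$ by $q_w^{N-1}/x$. By Chebotarev's theorem and \cite[Thm.\ 1]{Car}, $\rho\cong\rho^\vee\otimes\nu$ over this quotient. By Schur's lemma, transposition multiplies the resulting form by a scalar of square $1$. As $p$ is odd, this scalar is $\pm1$ and is determined modulo $\m$.
\end{proof}

\begin{lem}\label{lem:unram}
Let $\rb$ be orthogonal with multiplier $\bar\nu$. Let $v\nmid p$ be a prime at which $\rb$ is unramified and such that $\sigma=\Frob_v$ is as in {\rm (A)}. Then every orthogonal lift $\rho$ of $\rb$ with multiplier $\nu$ to an Artinian local ring is unramified at $v$.
\end{lem}
\begin{proof}
Otherwise, reduce modulo the first power of the maximal ideal at which ramification appears. The tame relation then shows that $q_v\equiv-1$ is an eigenvalue of $\Frob_v$ on $\mathfrak{so}(\rb)=\Lambda^2\rb\otimes\bar\nu^{-1}$. So the eigenvalues $a_1,\dots,a_N$ of $\rb(\Frob_v)$ satisfy $a_ia_j=1$ for some $i\neq j$. By self-duality, $-1/a_j=-a_i$ is an eigenvalue. By (A), $a_i=\pm1$. Hence $a_j=a_i$, which contradicts simplicity.
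\end{proof}

\section{A Steinberg test vector}\label{sect:local}
This section is local, and we resume the notation of \S\ref{sect:basic}.

\subsection{Bernstein's operators}
Let ${\rm Iw}\subset J'\subset J\subset K_v$ be the standard parahoric subgroups of types $(1,\dots,1)$, $(1,1,N-2)$ and $(2,N-2)$. For a smooth $\OO[G(F_v)]$-module $\pi$, let $\tr:\pi^{J'}\to\pi^J$ and $\Tr:\pi^J\to\pi^{K_v}$ be the trace maps. We recall the following from Bernstein's presentation, cf.\ \cite{HKP}.

There are commuting invertible operators $x_1,\dots,x_N$ on $\pi^{\rm Iw}$, functorial in $\pi$. We normalize them so that $q^{n-1}x_1$ is the Hecke operator of $\diag(\varpi,1,\dots,1)$, and $P_v(u)=\prod_i(u-q^{n-1}x_i)$ on $\pi^{K_v}$. Put
$$\cZ:=\OO[x_1^{\pm1},\dots,x_N^{\pm1}]^{S_N}\ \subset\ \cA:=\OO[x_1^{\pm1},\dots,x_N^{\pm1}]^{S_2\times S_{N-2}}.$$
Then $\cZ$ is the spherical Hecke algebra, $\cA$ preserves $\pi^J$, and $\cA[x_1]$ preserves $\pi^{J'}$. The map $\tr$ is $\cA$-linear and $\Tr$ is $\cZ$-linear. For $f\in\cA[x_1]$ and $y\in\pi^J$,
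\begin{equation}\label{eq:tr}
\tr(fy)=\frac{f(x_1,x_2)(qx_1-x_2)-f(x_2,x_1)(qx_2-x_1)}{x_1-x_2}\,y.
\end{equation}
For $f\in\cA$ and $y\in\pi^{K_v}$, we have $\Tr(fy)=c(f)y$, where
\begin{equation}\label{eq:Tr}
c(f):=\sum_{w\in S_N/(S_2\times S_{N-2})}w\Big(f\prod_{i\leq2<j}\frac{qx_i-x_j}{x_i-x_j}\Big)\in\cZ.
\end{equation}
All of these are identities in the torsion-free modules compactly induced from $\OO$. So they hold integrally, although $p$ may divide the indices of the subgroups.

\begin{lem}\label{lem:inj}
For every non-zero polynomial $f\in\OO[u]$, the operator $f(x_1)$ is injective on $\MM^{\rm Iw}$.
\end{lem}
\begin{proof}
Extend scalars to the field of fractions of $\OO[t^{\pm1}]$. Let $P$ be the stabilizer of the line through the first basis vector $e_1$, and $U_P$ its unipotent radical. The map $\MM^{\rm Iw}\to\MM_{U_P}$ is injective, because its kernel is $x_1$-power torsion. Up to a power of $q$, it carries $x_1$ to $z:=\diag(\varpi,1,\dots,1)$.

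Stratify the involutions $\theta\in G/H$ by the closed conditions $\theta e_1=\pm e_1$ and their complement. As the Jacquet functor is exact, it suffices to show that $f(q^jz)$ is injective on the coinvariants of each stratum, for all $j\in\Z$.

A closed stratum is the $P$-orbit of a diagonal involution. The element $z$ fixes this point and is central in $P/U_P$. So it acts on the coinvariants by $t^{\pm1}$ times a power of $q$, which is transcendental over $\OO$. On the open stratum, consider the valuation of the non-zero vector $\theta e_1\in F_v^N/F_ve_1$. It is locally constant, invariant under $U_P$, and shifted by $1$ under $z^{-1}$. So the coinvariants are $\Z$-graded and $z$ is a bijection of non-zero degree. In both cases the claim follows.
\end{proof}

\subsection{The vector $\xi$}
Assume that $q\equiv-1$ mod $p$. Let $\m_v\subset\cZ$ be a maximal ideal with residue field $k$, such that $1$ and $-1$ are simple roots of $\prod_i(u-x_i)$ mod $\m_v$. Equivalently, they are simple roots of $P_v$ mod $\m_v$.

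Let $\n\subset\cA$ be the maximal ideal over $\m_v$ at which $\{x_1,x_2\}=\{1,-1\}$. By Hensel's lemma, $\cA/\n=k$ is a direct factor of $\cA/\m_v\cA$. Let $e_\n\in\cA$ lift its idempotent. Since $x_1+x_2\in\n$,
\begin{equation}\label{eq:en}
e_\n\cdot(x_1+x_2)\in\m_v\cA.
\end{equation}

\begin{prop}\label{prop:xi}
There are $\xi\in\MM^{J'}$ and $c_v\in\cZ\setminus\m_v$, such that
$$\tr\xi=0\qquad\text{and}\qquad\Tr\big(e_\n\tr(x_1\xi)\big)=(t-t^{-1})\,c_v\,\varphi_0 .$$
\end{prop}
\begin{proof}
Functions of pairs of lattices $L\subset L_1$ of index $q$ give elements of $\MM^{J'}$. On these,
$$(q^{n-1}x_1\varphi)(L\subset L_1)=\sum\varphi(L_{-1}\subset L),$$
the sum being over the sublattices $L_{-1}\subset L$ of index $q$ which do not contain $\varpi L_1$. Let $\varphi_\pm(L\subset L_1)$ be $\varphi_0(L)$ if $L_1\subseteq L+E^\pm$, and $0$ otherwise.

The sum for $\varphi_+$ is zero unless $L$ is split and $L_1\not\subseteq L+E^-$. In that case its non-zero terms correspond to the hyperplanes of $L^+/\varpi L^+$ avoiding a given line. There are $q^{n-1}$ of them, and each contributes $t\varphi_0(L)$. The same count applies to $\varphi_-$, so
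$$x_1\varphi_+=t(\varphi_0-\varphi_-),\qquad x_1\varphi_-=t^{-1}(\varphi_0-\varphi_+).$$
Hence $(x_1^2-1)\varphi_\pm=(t^{\pm1}x_1-1)\varphi_0$, and $\xi_0:=\varphi_+-\varphi_-$ satisfies
\begin{equation}\label{eq:xi0}
(x_1^2-1)\,\xi_0=(t-t^{-1})\,x_1\varphi_0.
\end{equation}

We now localize the $\cA$-module $\MM^{J'}$ at $\n$. Lem.\ \ref{lem:basic}(1) is equivalent to
$$\prod_j(q-ux_j)\,\varphi_0=q^n\prod_j(u-x_j)\,\varphi_0.$$
Putting $u=x_1$ gives $\prod_j(q-x_1x_j)\varphi_0=0$. At the two maximal ideals of $\cA[x_1]$ over $\n$, we have $q=-1$, $x_1=\pm1$ and $x_j\neq\pm1$ for $j\geq3$. So the product of the factors with $j\neq2$ is a unit, and $x_1x_2-q$ kills $\varphi_0$. By \eqref{eq:xi0} and Lem.\ \ref{lem:inj} it kills $\xi_0$, and therefore also $\tr\xi_0$ and $\tr(x_1\xi_0)$.

Put $\Theta:=(x_1^2-1)(x_2^2-1)\in\cA$. On the kernel of $x_1x_2-q$ it equals $x_1^{-2}(x_1^2-1)(q^2-x_1^2)$, so it is injective there by Lem.\ \ref{lem:inj}. By \eqref{eq:xi0},
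$$\Theta\xi_0=(t-t^{-1})(qx_2-x_1)\varphi_0.$$
Formula \eqref{eq:tr} gives $\tr((qx_2-x_1)\varphi_0)=0$ and
$$\tr\big(x_1(qx_2-x_1)\varphi_0\big)=(qx_1-x_2)(qx_2-x_1)\varphi_0=q\,\Theta\,\varphi_0.$$
Cancelling $\Theta$, we obtain $\tr\xi_0=0$ and $\tr(x_1\xi_0)=q(t-t^{-1})\varphi_0$ in the localization. Choose $d\in\cA\setminus\n$ such that both identities hold in $\MM$ after multiplication by $d$. Put $\xi:=d\xi_0$ and $c_v:=q\,c(e_\n d)$.

It remains to see that $c_v\notin\m_v$. Over the completion $\hat\cZ$ at $\m_v$, we may replace $e_\n d$ by a unit times the idempotent of $\cA\otimes_\cZ\hat\cZ$ belonging to $\n$, without changing $c_v$ mod $\m_v$. For this idempotent, only the term of \eqref{eq:Tr} with $\{x_1,x_2\}\equiv\{1,-1\}$ remains. Its numerator and denominator are units, because $\{qx_1,qx_2\}\equiv\{1,-1\}$ as well.
\end{proof}

\subsection{In summary: Two intertwining maps}
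Put $\PP_v:=\ind_{K_v}R$ and $\PP'_v:=\ind_{J}(W\otimes R)$, both induced to $G(F_v)$. A morphism $\PP_v\to\pi$ is the same as a vector in $\pi^{K_v}$.

\begin{prop}\label{prop:local}
Let $\m_v$ be as above, let $a\geq1$, and assume $q\equiv-1$ mod $p^{a+r}$. There are $G(F_v)$-equivariant maps
$$\PP_v\ \xrightarrow{\ \beta_v\ }\ \PP_v'\ \xrightarrow{\ \Xi_v\ }\ \MM\otimes R$$
with the following properties.
\begin{enumerate}
\item $\Xi_v\circ\beta_v=(t-t^{-1})\,c_v\,\varphi_0$, where $c_v\in\cZ\setminus\m_v$.
\item Modulo $Y^a\PP'_v$, the map $\beta_v$ lies in $\m_v\cdot\Hom(\PP_v,\PP'_v/Y^a\PP'_v)$.
\end{enumerate}
\end{prop}
\begin{proof}
Taking the coefficient of $t^0$ identifies $\MM$ with $C_c^\infty(G(F_v)/H^1,\OO)$, where $H^1\subset H(F_v)$ is defined by $|\det h_1|=|\det h_2|$. So $\MM^{J^0}$ is a permutation module for $\Gamma$. The vector $\xi$ lies in it, is invariant under the Borel subgroup, and has trace zero. Let $w_0\in W$ be the vector of Prop.\ A in the appendix. By part (1) of that proposition, there is a map $\Xi_v$ with $\Xi_v(w_0)=\xi$. Let $\beta_v$ be given by the vector $\Tr(e_\n\tr(x_1w_0))\in(\PP'_v)^{K_v}$. Then (1) is Prop.\ \ref{prop:xi}.

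By Prop.\ A(2), $w_0$ is $J$-invariant modulo $Y^a$. So there, by \eqref{eq:tr}, $\beta_v$ is given by $q\Tr(e_\n(x_1+x_2)w_0)$. Now (2) follows from \eqref{eq:en}.
\end{proof}

\section{A vanishing result for orthogonal Galois representations}\label{sect:vanishing}
In this section, $\rb_\m$ is irreducible and {\it orthogonal} with multiplier $\bar\nu$, and it satisfies (A) and (B).

\subsection{Auxiliary primes}
With $\delta$ from Prop.\ \ref{prop:galois}, put
$$a_0:=\delta^2(b+1),\qquad a:=a_0(b+1).$$
We call $v\notin S$ {\it auxiliary}, if it has degree one, $q_v\equiv-1$ mod $p^{a+r}$, and $\Frob_v$ is as in (A). The prime-to-$p$ part of $\sigma$ has the same eigenvalues as $\sigma$ and has cyclotomic character exactly $-1$. So there are infinitely many auxiliary primes. Prop.\ \ref{prop:local} applies to each of them, with $\m_v=\m\cap\cZ$.

From now on, $Q$ denotes a finite set of auxiliary primes with distinct residue characteristics. The module $\PP_Q$ is the restricted tensor product of $\ind_{K_S}V^\vee$, the $\PP'_v$ for $v\in Q$, and the $\PP_v$ for $v\notin S\cup Q$. Let $\KK_Q$ be the complex obtained by replacing each $\PP'_v$ by
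$$\PP'_v\xrightarrow{\ Y_v^a\ }\PP'_v\qquad\text{(in homological degrees 1 and 0).}$$
Its term of degree zero is $\PP_Q$. For $Q\subseteq Q'$, the $\beta_v$ give a chain map $\KK_Q\to\KK_{Q'}$. Observe that $H^b(\KK_\emptyset)=H^b(\SSS_K,V)$.

\subsection{Lifting to the Koszul complex}
\begin{prop}\label{prop:lift}
Let $S'\supseteq S\cup Q$ be full. If a cocycle in $\Hom_{G(\A_f)}(\PP_Q,\CC^b)$ is killed by $\fa^{S'}$, then its class lies in the image of $H^b(\KK_Q)_\m\to H^b(\PP_Q)_\m$.
\end{prop}
\begin{proof}
Let $\T$, $I$ and $\rho$ be as in Prop.\ \ref{prop:galois}. By Lem.\ \ref{lem:sign} and Lem.\ \ref{lem:unram}, $\rho$ mod $\fa^{S'}$ is unramified at each $v\in Q$. Hence $Y_v^\delta\in I+\fa^{S'}\T$, and so
$$Y_v^{\delta^2}\in\fa^{S'}\T.$$
Put $C:=\Hom_{G(\A_f)}(\PP_Q,\CC^\bullet)_\m$. This is a complex of $\T^{S'}[Y_v:v\in Q]$-modules. Choose $\alpha_1,\dots,\alpha_l\in\fa^{S'}$ which generate $\fa^{S'}\T$, and form the cohomological Koszul complex
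$$C':=\Kos(\alpha_1,\dots,\alpha_l;C).$$
It lives in degrees $\geq0$ and maps to $C$. Since the $\alpha_i$ kill the given cocycle, the latter is also a cocycle of $C'$. Let $x\in H^b(C')$ be its class.

For $j\leq b$, $H^j(C')$ has a filtration of at most $b+1$ steps, whose quotients are subquotients of the Koszul cohomology of the modules $H^i(C)$, $i\leq b$. These are killed by the $\alpha_i$, hence by $Y_v^{\delta^2}$. So every $Y_v^{a_0}$ kills $H^j(C')$ for $j\leq b$.

For $s\geq1$ consider $\Kos((Y_v^{sa_0})_{v\in Q};C')$. It has a spectral sequence, in which $E_1^{i,j}(s)$ is a sum of copies of $H^j(C')$, indexed by the subsets $\Sigma\subseteq Q$ with $i$ elements. The transition map from $s$ to $s+1$ multiplies the component $\Sigma$ by $\prod_{v\in\Sigma}Y_v^{a_0}$. It is therefore the identity on $E_1^{0,j}$, and zero on $E_1^{i,j}$ for $i\geq1$ and $j\leq b$. We have $x\in E_2^{0,b}(1)$. If $x\in E_{s+1}^{0,b}(s)$, then $d_{s+1}x$ dies under the transition map, so $x\in E_{s+2}^{0,b}(s+1)$. By induction, $x$ lies in $E_{b+2}^{0,b}(b+1)=E_\infty^{0,b}(b+1)$.

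Thus $x$ lifts to $\Kos((Y_v^a)_v;C')$. This complex maps to $\Kos((Y_v^a)_v;C)$, which computes $H^*(\KK_Q)_\m$.
\end{proof}

It is essential that the exponent $a$ does not depend on $Q$.

\subsection{The choice of $Q$}
\begin{prop}\label{prop:zero}
There is a set $Q$ such that the map $H^b(\KK_Q)_\m\to H^b(\SSS_K,V)_\m$, induced by the $\beta_v$, is zero.
\end{prop}
\begin{proof}
Let $E_2^{i,j}(Q)$ denote the terms of \eqref{eq:ss} for $\KK_Q$, localized at $\m$. We claim that every $Q$ is contained in some $Q'$, such that $E_2^{i,j}(Q')\to E_2^{i,j}(Q)$ is zero whenever $i+j=b$.

The targets have finite length, so they are killed by $\m^l$ for some $l$. Let $Q'=Q\sqcup\Sigma$, where $\Sigma$ consists of $l$ further auxiliary primes. Write $H_j(\KK_Q)=\mathcal N\otimes\bigotimes_{v\in\Sigma}\PP_v$, where $\mathcal N$ is a representation of the group away from $\Sigma$. The map to $H_j(\KK_{Q'})$ factors as
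$$\mathcal N\otimes\bigotimes_{v\in\Sigma}\PP_v\ \longrightarrow\ \mathcal N\otimes\bigotimes_{v\in\Sigma}\PP'_v/Y_v^a\PP'_v\ \longrightarrow\ H_j(\KK_{Q'}),$$
the second arrow being the K\"unneth map. By Prop.\ \ref{prop:local}(2), it is a sum of equivariant maps, each precomposed with a Hecke operator in $\prod_{v\in\Sigma}\m_v\subseteq\m^l$. This proves the claim.

Hence $H^b(\KK_{Q'})_\m\to H^b(\KK_Q)_\m$ moves the filtration defined by \eqref{eq:ss} by one step. This filtration has $b+1$ steps. Starting from $\emptyset$ and applying the claim $b+1$ times, we obtain the proposition.
\end{proof}

We fix such a $Q$ and a full set $S_Q\supseteq S\cup Q$.

\begin{cor}\label{cor:killed}
Let $\ell\notin S_Q$ be a prime of $F$. Let $\chi'$ be a character with values in some $\Lambda$ as in \S\ref{sect:zeta}, unramified outside $S\cup\{\ell\}$. Let $\varphi':V^\vee\to\MM_{\chi'}$ be $K$-equivariant and equal to the basic function outside $S\cup\{\ell\}$. Then the class $z'\in H^b(\SSS_K,V)_\m\otimes_R\Lambda$ of $\zeta\circ\varphi'$ satisfies
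$$\prod_{v\in Q}\big(\chi'(\varpi_v)^{-1}-\chi'(\varpi_v)\big)\cdot z'=0.$$
\end{cor}
\begin{proof}
At each $v\in Q$, replace the basic function by $\Xi_v$, specialized at $t=\chi'(\varpi_v)^{-1}$. Composing with $\zeta$ gives a cocycle in $\Hom_{G(\A_f)}(\PP_Q,\CC^b)\otimes_R\Lambda$. By Lem.\ \ref{lem:basic}(1) it is killed by $\fa^{S'}$, for any full $S'\supseteq S_Q\cup\{\ell\}$. Apply Prop.\ \ref{prop:lift} and Prop.\ \ref{prop:zero} to its coordinates in a basis of $\Lambda$. They show that its pull-back along $\bigotimes_v\beta_v$ has class zero at $\m$. By Prop.\ \ref{prop:local}(1), this class is the left-hand side above, multiplied by $\prod_vc_v$. The $c_v$ are invertible at $\m$.
\end{proof}

\subsection{Twisting}
For the trivial character the corollary is empty. We therefore deform the character.

\begin{lem}\label{lem:kummer}
Let $\chi$ be a character as in \S\ref{sect:zeta}, unramified outside $S$. There is $c\geq0$ with the following property. For every $M$ there are a prime $\ell\notin S_Q$ and a homomorphism $\lambda$ from the ray class group modulo $\ell$ to $\Z/p^M$, such that $\lambda(v)=p^c$ for all $v\in Q$, and
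$$q_\ell\equiv1\bmod p^M,\qquad\chi(\varpi_\ell)=1,\qquad\det(1-\rb_\m(\Frob_\ell))\neq0.$$
\end{lem}
\begin{proof}
Let $h$ be the class number of $F$ and let $\pi_v$ generate the ideal $v^h$. Let $\mathcal U\subset F^\times$ be generated by the units and the $\pi_v$, $v\in Q$. Let $f:\mathcal U\to\Z$ be trivial on the units, with $f(\pi_v)=1$.

As $\mathcal U$ is finitely generated, the Kummer map
$$G_{F(\mu_{p^\infty})}\to\Hom(\mathcal U,\Z_p(1))\cong\Hom(\mathcal U,\Z_p)$$
has open image. So does its restriction to the open subgroup on which $\rb_\m$ and the finite-order character $\chi$ are trivial. Hence some $\gamma$ in this subgroup has image $p^cf$, for some $c$. The prime-to-$p$ part $\tau'$ of the element $\tau$ of (B) acts trivially on all abelian extensions of $F$. It has Kummer image zero, and $\rb_\m(\tau')$ has the same eigenvalues as $\rb_\m(\tau)$.

By Chebotarev's theorem, choose $\ell$ with arithmetic Frobenius sufficiently close to $\tau'\gamma$. Then the three displayed conditions hold, and the power residue symbol at $\ell$ is a homomorphism $\omega:\F_{q_\ell}^\times\to\Z/p^M$ which restricts to $p^cf$ on $\mathcal U$. For an ideal $\mathfrak b$ prime to $\ell$, let $\lambda(\mathfrak b)$ be the value of $\omega$ on a generator of $\mathfrak b^h$. This is well-defined, as $\omega$ kills the units.
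\end{proof}

\begin{thm}\label{thm:vanishing}
If $\rb_\m$ is irreducible and orthogonal with multiplier $\bar\nu$, and satisfies {\rm (A)} and {\rm (B)}, then $Z(K,V)_\m=0$.
\end{thm}
\begin{proof}
Let $z$ be the $\m$-component of a linear cycle $z(\chi,\varphi_S)$. Let $c$ be as in Lem.\ \ref{lem:kummer}, let $l$ be the length of $R$, and put
$$j:=l\,|Q|\,p^c,\qquad\Lambda:=R[X]/(X^{j+1}).$$
Choose $M\geq r$ such that $(1+X)^{p^M}=1$ in $\Lambda$. Then choose $\ell$ and $\lambda$ by the lemma. Regard $\lambda$ as a character of the id\`eles, and put $\chi':=\chi\cdot(1+X)^\lambda$. Thus $\chi'\equiv\chi$ mod $X$.

As $\lambda$ is unramified at $S$, it is trivial on compact subgroups of $\prod_{v\in S}H(F_v)$. So $\varphi_S$ lifts to a $K_S$-equivariant map $\varphi'_S$ for $\chi'$, one double coset at a time. At $\ell$, the character $\chi'$ is tame, and it is trivial modulo $X$. By Lem.\ \ref{lem:basic}(2), the characteristic function of $\Omega$ lifts to a $K_\ell$-invariant function $\varphi'_\ell$ for $\chi'$. Together with the basic functions elsewhere, these define a class $z'$ as in Cor.\ \ref{cor:killed}. Again by Lem.\ \ref{lem:basic}(2),
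\begin{equation}\label{eq:norm}
z'\equiv(-1)^nP_\ell(1)\,z\mod X.
\end{equation}
Here $P_\ell(1)\notin\m$, by the choice of $\ell$.

Let $f\in\Lambda$ be the product which kills $z'$ by Cor.\ \ref{cor:killed}. Modulo the maximal ideal of $R$, each of its factors is a unit times $\bar\chi(\varpi_v)^2(1+X^{p^c})^2-1$. This vanishes to order at most $p^c$ at $X=0$, as $p$ is odd. So $X^{|Q|p^c}$ lies in the ideal generated by $f$ and the maximal ideal of $R$. Taking $l$-th powers, $X^j\in f\Lambda$. Hence $X^jz'=0$, which means that $z'\equiv0$ mod $X$. By \eqref{eq:norm}, $z=0$.
\end{proof}

\section{A symplecticity result for the linear period}\label{sect:main}

\subsection{The Galois representation of the linear cycles}
We can now prove our first main theorem.

\begin{thm}\label{thm:main}
Let $F$ be a totally real or CM field, $n\geq2$ and $p$ odd. Let $\m\subset\T^S$ be a maximal ideal with $Z(K,V)_\m\neq0$. Assume that $\rb_\m$ is irreducible and satisfies {\rm (A)} and {\rm (B)}. Let $\T_Z$ be the image of $\T^S$ in the endomorphisms of $Z(K,V)_\m$. Then there are an ideal $I\subset\T_Z$ with $I^\delta=0$ and a continuous representation
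$$\rho:G_F\to\GSp_{2n}(\T_Z/I)$$
with multiplier $\nu$, such that $\rho(\Frob_v)$ has characteristic polynomial $P_v$ for all $v\notin S$. In particular, $\rb_\m$ is symplectic.
\end{thm}
\begin{proof}
By Lem.\ \ref{lem:basic}(1), $\T_Z$ is a quotient of $\T/\fa^S\T$, where $\T$ is the algebra of Prop.\ \ref{prop:galois} for $Q=\emptyset$ and $S'=S$. By Lem.\ \ref{lem:sign}, the resulting representation is orthogonal or symplectic, according to the type of $\rb_\m$. The first case is excluded by Thm.\ \ref{thm:vanishing}.
\end{proof}

\begin{cor}\label{cor:eigen}
Let $x\in H_c^{\dim\SSS_K-b}(\SSS_K,V^\vee)_\m$, for instance a Hecke eigenclass. Assume that $\rb_\m$ is irreducible and satisfies {\rm (A)} and {\rm (B)}. If $x$ has a non-zero period over some linear cycle, then $\rb_\m$ is symplectic with multiplier $\bar\nu$.
\end{cor}
\begin{proof}
Under Poincar\'e duality, the adjoint of $T_{v,i}$ is $T_{v,N-i}T_{v,N}^{-1}$. On $Z(K,V)$ this acts as $T_{v,i}$. So $Z(K,V)_\m\neq0$, and Thm.\ \ref{thm:main} applies.
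\end{proof}

\subsection{A converse over totally real fields}
The new direction in the next theorem is Thm.\ \ref{thm:main}. The other one combines known results in characteristic zero.

\begin{thm}\label{thm:converse}
Let $F$ be totally real and let $\rb:G_F\to\GL_{2n}(k)$ be continuous and irreducible, satisfying {\rm (A)} and {\rm (B)}. Then the following assertions are equivalent:
\begin{enumerate}
\item $\rb$ is symplectic with multiplier $\bar\nu$.
\item There are a finite totally real extension $F'/F$, linearly disjoint from the field cut out by $\rb\times\bar\varepsilon$, and data $R,K,V,\m$ over $F'$, such that $Z(K,V)_\m\neq0$ and $\rb_\m\cong\rb|_{G_{F'}}$.
\end{enumerate}
\end{thm}
\begin{proof}
Irreducibility, (A), (B) and (1) depend only on the image of $\rb\times\bar\varepsilon$. So (2) implies (1) by Thm.\ \ref{thm:main}.

Assume (1) and fix $\C\cong\overline\Q_p$. By \cite[Thm.\ 3.1.2]{BLGGT}, over some $F'$ as in (2), $\rb$ comes from an essentially self-dual cuspidal representation $\pi$ of weight zero, whose similitude character is residually trivial. This character has odd order, so after a twist $\pi$ is self-dual. After a quadratic base change, $[F':\Q]$ is even. Then $\SO_{2n+1}/F'$ has an inner form which is compact at infinity and split at all finite places. The archimedean parameters of $\pi$ are not orthogonal, so $\pi$ is of symplectic type. It descends to this inner form by the multiplicity formula of \cite{Art,Tai}.

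On the inner form, fix a regular weight. At a sufficiently small level, the forms modulo $p$ of this weight are a sum of copies of those of trivial weight, and their systems of eigenvalues lift to characteristic zero. We thus find an automorphic representation of regular weight with residual representation $\rb|_{G_{F'}}$. As the latter is irreducible, its transfer $\Pi$ to $\GL_{2n}$ is cuspidal. It has a Shalika model by \cite{JS}. The point $s=\tfrac32$ is critical, by regularity, and $L(\tfrac32,\Pi)\neq0$.

By \cite[\S\S6--7]{GR} and Sun's non-vanishing theorem \cite{Sun}, the period over $H$ of a suitable top-degree class of $\Pi$, twisted by $\|\det h_1/\det h_2\|$, is a non-zero multiple of this $L$-value. Up to a scalar, this period is the pairing with a class given by \eqref{eq:zeta} over $\OO$, where $\chi$ is the $p$-adic avatar of the twisting character and the coefficients are a lattice $V_0$ in an algebraic representation. So this class is non-zero in the finitely generated $\OO$-module $H^b(\SSS_K,V_0)_\m$, where $\m$ belongs to $\Pi$. For large $r$, its reduction modulo $p^r$ is a linear cycle which is non-zero at $\m$.
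\end{proof}

\appendix
\section*{Appendix}
We use the notation of \S\ref{sect:W}. Let $B\subset\Gamma$ be the Borel subgroup fixing $\infty\in\mathbb P^1:=\mathbb P^1(\F_q)$. Its order is prime to $p$.

\begin{propa*}
There is a $B$-invariant vector $w_0\in W$ with the following properties.
\begin{enumerate}
\item Let $M$ be a permutation $\OO[\Gamma]$-module, and let $\xi\in M^B$ satisfy $\sum_{\gamma\in\Gamma/B}\gamma\xi=0$. Then some $\Gamma$-equivariant map $W\to M$ sends $w_0$ to $\xi$.
\item If $m\geq a+r$, then the image of $w_0$ in $W/(p^r,Y^a)W$ is $\Gamma$-invariant.
\end{enumerate}
\end{propa*}
\begin{proof}
Define $\omega:\OO[\mathbb P^1]\to{\rm Ind}_U^\Gamma\psi$ by
$$\omega(f)(\gamma):=\sum_{x\in\F_q}\psi(x)\,(\gamma f)(x).$$
It factors through the Steinberg lattice $L:=\OO[\mathbb P^1]/\OO$, so it has values in $W$. Let $w_0$ be the image of the point $\infty$. Suppose that $\omega(f)$ vanishes over $k$. Then on every affine chart the non-trivial Fourier coefficients of $f$ vanish over $k$, so $f$ is constant over $k$. Hence $L\to W$ is injective with torsion-free cokernel.

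(1) The vector $\xi$ defines a map $L\to M$. The obstruction to extending it to $W$ lies in $H^1(\Gamma,\Hom_\OO(W/L,M))$. Both $W$ and $\OO[\mathbb P^1]$ are projective. Shifting dimensions twice in Tate cohomology gives
$$H^1(\Gamma,\Hom_\OO(W/L,M))\cong\hat H^0(\Gamma,\Hom_\OO(L,M))\cong\hat H^{-1}(\Gamma,M).$$
The last group vanishes by Shapiro's lemma, as $\OO$ is torsion-free.

(2) Let $e_{\rm St}$ be the central idempotent of St. Let $\phi\in{\rm Ind}_U^\Gamma\psi$ be the generator with support $U$ and $\phi(1)=1$. Put $f_\psi:=\sum_{x\in\F_q}\psi(-x)[x]$. Both $e_{\rm St}\phi$ and $\omega(f_\psi)$ lie on the $\psi$-eigenline of $U$ in St. Their values at $1$ are $q^2/|\Gamma|=q/(q^2-1)$ and $q$. So
$$\omega(f_\psi)=(q^2-1)\,e_{\rm St}\phi.$$
The translates of $f_\psi$ span the elements of $\OO[\mathbb P^1]$ of sum zero. Therefore $(\gamma-1)w_0\in p^me_{\rm St}W$ for all $\gamma\in\Gamma$.

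Put $\Phi(u):=\prod(u-y_\vartheta)$, with one factor for each $\pi_\vartheta$. Then $\Phi(0)=\pm p^m$. Each $y_\vartheta$ has $p$-adic valuation at most $1<m$, so $\Phi(-(q+1)/q)$ has valuation $m$ as well. By \eqref{eq:Y}, $\Phi(Y)$ acts on $W$ as a unit times $p^me_{\rm St}$. Finally, group the $\vartheta$ by their order. This writes $\Phi$ as a product of $m$ polynomials in the ideal $(p,u)\subset\Z[u]$. Hence $\Phi\in(p^r,u^a)$, and (2) follows.
\end{proof}

\end{document}
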